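\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{conjecture}[subsection]{Conjecture}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\pdiv}{\mathscr{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bH}{\mathbf{H}}
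\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\ns}[1]{{}^{*}#1}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Nowhere density of Hecke orbits of subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a proper subvariety, defined over $\overline{\Q}_p$, of the moduli space of principally polarized abelian varieties. We prove that its Hecke orbit is $p$-adically nowhere dense in the locus of good reduction with slopes in $\{0,\frac12,1\}$. There is no restriction on $p$, the dimension or the $p$-rank. As an application, in dimension at least $4$ an abelian variety with these slopes has a dense open set of lifts isogenous to no Jacobian. We also show that the reduction of a supersingular Hecke orbit is generically locally constant. The proofs combine $p$-adic Hodge theory with the action of automorphism groups on deformation rings.
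\end{abstract}

\maketitle

\section{Introduction}
Let $Z$ be a proper closed subvariety of the moduli space $\cA_g$ of principally polarized abelian varieties. By the \emph{Hecke orbit} of $Z$ we mean the set of points admitting an isogeny to a point of $Z$ which respects polarizations up to a scalar. Over the complex numbers, even the Hecke orbit of a point is dense. Over $\Cp$ one expects the opposite. The following folklore conjecture is recorded by Fu in \cite[Conjecture 1.3]{Fu25}.

\begin{conjecture}\label{conj}
The Hecke orbit of $Z$ is nowhere dense in $\cA_g(\Cp)$.
\end{conjecture}

On the locus of good reduction, the work of Maulik and Poonen \cite{MP} gives this when $Z$ is a point or has generically extra endomorphisms; see \cite{Fu26b}. For $g=1$ the distribution of Hecke orbits is described in \cite{HMR}. In any dimension, Kisin, Lam, Shankar and Srinivasan \cite{KLSS} proved that the Hecke orbit of a point over a local field has finite reduction if the point has supersingular reduction.

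For general $Z$, the closest result we know is Fu's theorem \cite{Fu26b} for projective Shimura varieties uniformized by Drinfeld spaces. It rests on the quasi-compactness of $Z$ and the properness of a group action. Neither is available in the residue discs of $\cA_g$, and an analytic curve which is not quasi-compact can have a dense orbit \cite{Fu26a}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $Z\subsetneq\cA_g$ be a closed subvariety defined over $\overline\Q_p$. Its Hecke orbit is nowhere dense in the open subset of $\cA_g(\Cp)$ of abelian varieties having good reduction with all slopes in $\{0,\frac12,1\}$.
\end{theorem}

The theorem covers one Newton stratum of each $p$-rank, from the supersingular to the ordinary, and every point of $p$-rank at least $g-2$. The main difficulty is in the intermediate $p$-ranks. There the $p$-divisible group is an extension whose graded pieces and extension classes both vary, and an isogeny can expand some directions while contracting others.

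\begin{corollary}\label{cor:jac}
Let $\bar A$ be a principally polarized abelian variety over $\Fpbar$ of dimension $g\geq4$, with slopes in $\{0,\frac12,1\}$. Then a dense open set of its principally polarized lifts to $\cO_{\Cp}$ are isogenous to no Jacobian.
\end{corollary}

This gives a local proof that some abelian variety over $\overline\Q$ is isogenous to no Jacobian, a theorem of Tsimerman \cite{Tsi}; see also \cite{MZ}. That Conjecture \ref{conj} would have this consequence is noted in \cite{Fu25}.

The first step of the proof is a version in families of the finiteness theorem of \cite{KLSS}.

\begin{theorem}\label{thm:constant}
A supersingular residue disc of $\cA_g$ has a dense open set of points admitting a neighborhood $\cD$ with the following property. For every Hecke correspondence, each connected component of the preimage of $\cD$ under one projection is mapped into a single residue disc by the other.
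\end{theorem}

We then pull back an equation of $Z$ by a Hecke correspondence and study its valuation at the Gauss points of a polydisc. This is a piecewise affine function of the logarithmic radii. We show that its coefficients have very sparse $p$-adic expansions (Theorem \ref{thm:digits}), which keeps its corners away from an open set. The sparseness comes from symmetry. As in Chai's work in characteristic $p$ \cite{Chai}, the automorphisms of the special fiber act on the deformation ring. After we enlarge the \'etale part of the $p$-divisible group, the monodromy of the extension classes acts there too. Commutative algebra then produces almost invariant functions, and the theorem of Ax--Sen--Tate controls their valuations.

We do not prove Conjecture \ref{conj} in full. The last step needs the local-local part of the special fiber to be isoclinic. We also do not treat bad reduction, or subvarieties not defined over $\overline\Q_p$.

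\textbf{Outline of the paper:}
In \S~\ref{sec:constant} we prove Theorem \ref{thm:constant} by a convexity argument for Breuil--Kisin--Fargues modules. In \S~\ref{sec:translates} we choose the polydisc and construct the symmetries. In \S~\ref{sec:gap} we study almost invariant functions. We prove Theorem \ref{thm:main} and Corollary \ref{cor:jac} in \S~\ref{sec:main}.

\section{Local constancy for reductions of Hecke orbits}\label{sec:constant}

\subsection{} Let $k=\Fpbar$, $W=W(k)$ and $K_0=W[1/p]$, and normalize valuations by $v(p)=1$. Analytic spaces are Berkovich spaces. On a pro-finite \'etale cover we use completed rings of functions and completed residue fields. The letter $\Omega$ denotes a complete algebraically closed extension of $\Cp$.

Let $X'$ be a principally polarized supersingular $p$-divisible group over $k$ of dimension $h$, with covariant isocrystal $D$. Let $J$ be the group of its self-quasi-isogenies $\gamma$ which multiply the polarization by a scalar $c(\gamma)$, and write $\Aut(X')$ for the automorphisms in $J$. Let $\cM'$ be the space over $K_0$ of deformations $\pdiv'$ of $X'$, with a generator $\zeta$ of $\Z_p(1)$ and a basis $\tau$ of $T_p\pdiv'$ which is symplectic for $\zeta$. We use $\tau$ to identify $T_p\pdiv'[1/p]$ with $V=\Q_p^{2h}$.

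The Hodge--Tate filtration defines a map $\pi$ from $\cM'$ to the variety $\Fl$ of Lagrangians of $V$. Every Lagrangian $L\subset V\otimes\Omega$ arises from a $p$-divisible group over $\cO_\Omega$ \cite[Theorem B]{SW13}. We call $L$ supersingular if the special fiber of this group is. The supersingular locus of $\Fl$ is open. The Rapoport--Zink space of infinite level, in which $\cM'$ is open, is a pro-\'etale $J$-torsor over it (\cite[\S4.2]{CS}, \cite[\S23.3]{SW20}). Hence, over any complete extension of $K_0$,
\begin{equation}\label{eq:duality}
\parbox{0.84\textwidth}{the residue field at a point $\eta\in\cM'$ is the completion of a Galois extension of the residue field at $\pi(\eta)$, with group the stabilizer of $\eta$ in $\Aut(X')$.}
\end{equation}

\begin{defn}
A deformation of $X'$ with Hodge--Tate filtration $L$ is \emph{regular} if, for every isotropic $\Q_p$-subspace $V_1\subset V$, we have $L\cap(V_1\otimes\Omega)=0$ and the Lagrangian induced by $L$ on $V_1^\perp/V_1$ is supersingular.
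\end{defn}

\begin{lemma}\label{lem:regular}
The regular $\Cp$-points are open and dense in the deformation space of $X'$.
\end{lemma}
\begin{proof}
The conditions are open in $(V_1,L)$, and the $V_1$ form a compact set. So regularity is open in the Berkovich topology, and it suffices to find one regular Berkovich point in any given polydisc.

Say that a point has maximal rank if the rank of its value group modulo $\Q$ is the dimension of the ambient space. Let $\eta\in\cM'$ lie over a Gauss point of maximal rank in the polydisc. By \eqref{eq:duality}, $\pi(\eta)$ has maximal rank, so it lies on no proper subvariety of $\Fl$. By Abhyankar's inequality, its image under the dominant rational map to the Lagrangians of $V_1^\perp/V_1$ also has maximal rank. After an extension of scalars, this image lifts to a point of maximal residual transcendence degree. Such a point is supersingular, since the other Newton strata have smaller dimension \cite[Propositions 4.2.19, 4.2.23]{CS}.
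\end{proof}

\subsection{} We recall some facts from \cite[\S4.3]{BMS} and \cite[Lectures 12--14]{SW20}. Let $A_{\inf}=W(\cO_{\Omega^\flat})$, let $\xi$ generate the kernel of $A_{\inf}\to\cO_\Omega$, and for $\sigma>0$ put
\[
v_\sigma\Bigl(\sum p^i[a_i]\Bigr)=\min_i\,(i+\sigma v(a_i)).
\]
For an interval $I$, let $B_I$ be the ring of functions on the annulus $\sigma\in I$. The valuation $v_\sigma$ of a matrix over $B_I$ is concave in $\sigma$. The zero of $\varphi^{-m}(\xi)$ lies at $\sigma=p^m$. For $m\geq0$ we set
\[
Y_m=[p^{m-2/3},p^{m+2/3}],\qquad Y_{-1}=(0,p^{-1/3}],\qquad I_m=Y_{m-1}\cap Y_m.
\]

Fix an $\Omega$-point of $\cM'$. A lattice $T\subset V$ defines an isogenous group $\pdiv'_T$, whose Breuil--Kisin--Fargues module $M_T$ is a free $A_{\inf}$-module, functorial in $T$. It has the following properties.
\begin{enumerate}
\item $M_T\otimes B_I$ is obtained from $V\otimes B_I$ by allowing a simple pole along $\varphi^{-m}(L)$ at $\varphi^{-m}(\xi)$, for each $m\geq0$.
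\item $M_T\otimes W(\Omega^\flat)=T\otimes W(\Omega^\flat)$.
\item For $\sigma\geq p^{-2/3}$ we have $M_T\otimes B_I=D\otimes B_I$. This extends to $\sigma=\infty$, where $M_T$ specializes to the Dieudonn\'e lattice $D_T$ of the special fiber of $\pdiv'_T$.
\end{enumerate}
The limits of $v_\sigma$ at $0$ and $\infty$ are the $p$-adic valuations of the specializations in (2) and (3). Let $P$ be the matrix of $V\to D\otimes B_I$. For a suitable basis of $D$ we have $\varphi(P)=bP$, with $b$ a matrix over $\Q_p$ and $b^2=p$. So $v_\sigma(P^{\pm1})=\pm m/2+O(1)$ on $I_m$.

Any basis of $M_T\otimes B_I$ defines a norm at each $\sigma\in I$, which we write additively. The \emph{norm of $M_T$} is the one defined by a basis of $M_T$.

\begin{lemma}\label{lem:norm}
Fix a regular deformation over $\cO_{\Cp}$. Let $e_1,\dots,e_{2h}$ be a symplectic basis of its Tate module, with $e_i$ paired with $e_{2h+1-i}$. Let $T=\bigoplus p^{-w_i}\Z_pe_i$, where $w_1\geq\dots\geq w_{2h}$ and $w_{2h+1-i}=-w_i$. Then on $I_m$ the norm of $M_T$ is within $O(1)$ of the diagonal norm giving $e_i$ the valuation
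\[
m/2+\operatorname{sign}(w_i)\max(|w_i|-m/2,\,0).
\]
The bound is independent of $e$, $w$ and $m$.
\end{lemma}
\begin{proof}
The bases $e$ form a compact set, and all constants below are uniform on it. We may change the $w_i$ by a bounded amount, and so assume that $w_h$ exceeds a given constant.

Let $0\leq j\leq h$ and $V_j=\langle e_1,\dots,e_j\rangle$. Let $L_j$ be the Lagrangian induced on $V_j^\perp/V_j=\langle e_{j+1},\dots,e_{2h-j}\rangle$. By regularity,
\[
L=u_j\bigl(L_j\oplus\langle e_{2h-j+1},\dots,e_{2h}\rangle\bigr)
\]
with $u_j$ a bounded element of the unipotent radical of the stabilizer of $V_j$. Lift $u_j$ to an $A_{\inf}[1/p]$-point $\tilde u_j$ of this radical with bounded denominators. As $L_j$ is supersingular, it has a period matrix $P_j$, which we can choose in a compact set. Let $\beta_j$ consist of the $p^{-w_i}e_i$ for $i\leq j$, the columns of $P_j^{-1}$, and the $p^{-w_i}e_i/\log[\zeta]$ for $i>2h-j$. By (1), $\varphi^{-m}(\tilde u_j)\beta_j$ is a basis of $M_T\otimes B_{Y_m}$.

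On $I_m$ the norm defined by $\beta_j$ is within $O(1)$ of a diagonal norm, whose weights on the three blocks are $w_i$, $m/2$ and $w_i+m$. Consequently there is a constant integer $c_1$ such that, for $m\leq m_j:=2w_j-c_1$, our bases on $Y_{m-1}$ and $Y_m$ differ on $I_m$ by an integral unipotent matrix. They therefore define a single family of norms $\fn_j$, from $I_0$ to $I_{m_j}$. Here $m_0=\infty$. Let $\fn_{h+1}$ be the family on $Y_{-1}$ defined by $T$, and put $m_{h+1}=0$. Comparing weights, we see that $\fn_j$ is within $O(1)$ of $\fn_{j-1}$ on $I_{m_j}$. It is within $O(1)$ of the norm in the statement on $I_m$ for $m_{j+1}\leq m\leq m_j$.

Let $f_j(\sigma)$ be the valuation of the matrix expressing a basis for $\fn_j$ in a basis of $M_T$. This function is concave. We claim that
\[
f_j(\sigma')\geq f_j(\sigma)-O(1)\qquad\text{for }\sigma\leq\sigma'.
\]
The function $f_0$ has a finite limit at $\infty$ by (3), so it is nondecreasing. If the claim holds for $f_{j-1}$, then it holds for $f_j$ on $I_{m_j}$. By concavity, the slopes of $f_j$ to the left of $I_{m_j}$ are at least $-O(p^{-m_j})$. This region has length $O(p^{m_j})$, so the claim follows for $f_j$.

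By (2), $f_{h+1}$ tends to $0$ as $\sigma\to0$. Hence $f_j\geq-O(1)$ from $I_{m_{j+1}}$ to $I_{m_j}$, by descending induction on $j$. The same argument applies to the inverse matrices.
\end{proof}

\begin{proposition}\label{prop:constant}
Every regular $\Cp$-point $x_0$ has a neighborhood such that, on each connected component of its preimage in $\cM'$, the lattice $D_T$ is constant for every $T$ which is self-dual up to a scalar.
\end{proposition}
\begin{proof}
Let $c$ be a large constant. If the neighborhood is small, then for each $\Omega$-point $x$ above it there is a point $y$ above $x_0$ such that $L_x$ is close to $L_y$ and $v_\sigma(P_x^{-1}P_y-1)\geq c$ on $I_0$. As $P_x^{-1}P_y$ is fixed by $\varphi$, the inequality then holds on every $I_m$. We show that $D_T(x)=D_T(y)$.

By the Cartan decomposition, a multiple of $T$ is at distance at most $1$ from a lattice as in Lemma \ref{lem:norm}. Write $L_x=uL_y$, where $u\equiv1$ modulo $p^c$ lies in the unipotent radical of the stabilizer of $\langle e_1,\dots,e_h\rangle$. Lift $u$ to $\tilde u$ over $A_{\inf}$ with the same properties. We define isomorphisms from $M_T(y)\otimes B_I$ to $M_T(x)\otimes B_I$ as follows. On $Y_{-1}$ take the identity of $V$. On $Y_m$, for $0\leq m\leq2w_1$, take $\varphi^{-m}(\tilde u)$. On the remaining $Y_m$ take the identity of $D$, whose matrix on $V$ is $P_x^{-1}P_y$.

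On each overlap these maps differ by an isometry for the norm of $M_T(y)$. Indeed, the weights in Lemma \ref{lem:norm} decrease with $i$, so an upper unipotent matrix congruent to $1$ modulo $p^c$ is an isometry. For $m\geq2w_1$ the weights are equal, so every matrix congruent to $1$ modulo $p^c$ is an isometry.

The operator valuations of our maps therefore glue to a concave function on $(0,\infty)$. It tends to $0$ at $0$ and has a finite limit at $\infty$, so this limit is nonnegative. This says that $D_T(y)\subset D_T(x)$, and the inverse maps give the other inclusion.

Thus $D_T$ is defined over $W$ at every point above the neighborhood. Residue discs of $k$-points of the Rapoport--Zink space are open and disjoint, so $D_T$ is constant on connected components.
\end{proof}

Since prime-to-$p$ torsion is constant on a residue disc, Theorem \ref{thm:constant} follows from Lemma \ref{lem:regular} and Proposition \ref{prop:constant}.

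\section{Hecke translates of a polydisc}\label{sec:translates}

\subsection{} We now allow $h=0$. In that case $J=\Q_p^\times$, $\GSp_0=\mathbb G_m$, and $\cM'$ parametrizes the generators $\zeta$, so that \eqref{eq:duality} still holds.

For a finite free $\Z_p$-module $\Lambda$, consider the principally polarized group
\[
X'(\Lambda)=(\Lambda\otimes\Q_p/\Z_p)\times X'\times(\Lambda^\vee\otimes\mu_{p^\infty}).
\]
Write $\tilde X'$ and $\tilde\mu$ for the universal covers of $X'$ and $\mu_{p^\infty}$ \cite[\S3.1]{SW13}. They are sheaves of $\Q_p$-vector spaces, with a pairing $\langle\,,\rangle:\tilde X'\times\tilde X'\to\tilde\mu$. Given a linear map $a:\Lambda\to\tilde X'$ and a symmetric bilinear map $s:\Lambda\times\Lambda\to\tilde\mu$, the formula
\[
u(a,s)(\lambda,y,\nu)=\bigl(\lambda,\ y+a(\lambda),\ \nu+s(\lambda,\cdot)+\langle y+\tfrac12a(\lambda),a(\cdot)\rangle\bigr)
\]
defines a symplectic automorphism of the universal cover of $X'(\Lambda)$. Such automorphisms act on deformations by changing the rigidification \cite[\S4.2]{CS}. We denote by $[\pdiv',a,s]$ the result of applying $u(a,s)$ to the split deformation with local-local part $\pdiv'$.

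Any deformation takes this form once we choose a symplectic splitting of the slope filtration on its Tate module. For a direct summand of $\Lambda$, passing to the corresponding subquotient is a morphism of formal deformation spaces, and it restricts $a$ and $s$. The group $\GL(\Lambda)\times\Aut(X')$ acts on the formal deformation space, with $\gamma\in\Aut(X')$ sending $[\pdiv',a,s]$ to $[\gamma\pdiv',\gamma a,c(\gamma)s]$.

\subsection{} Add a prime-to-$p$ level structure, so that $\cA_g$ is a smooth $W$-scheme. Fix a $k$-point with slopes in $\{0,\frac12,1\}$. Its $p$-divisible group has the form $X'(\Lambda)$. Put $n=g(g+1)/2$.

Let $Q=N\rtimes\GSp_{2h}\subset\GSp_{2g}$ be the subgroup preserving the slope filtration and acting trivially on the \'etale quotient, with $N$ its unipotent radical. The data $(\pdiv',\zeta,\tau,a,s)$ form a $Q(\Z_p)$-torsor $\cM$ over the residue disc. For a finite extension $K/K_0$, let $K_1$ be the completion of $K(\mu_{p^\infty},(1+p)^{1/p^\infty})$. Let $\varrho\in\tilde\mu(\cO_{K_1})$ be a compatible system of $p$-power roots of $1+p$.

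The argument with a generic filtration in the next lemma is due to Chen \cite{Chen}. Openness of large monodromy is studied in \cite{Fu25}.

\begin{lemma}\label{lem:disc}
Every nonempty open subset of the residue disc contains a closed polydisc $\cD=\{v(t_i)\geq0\}$, defined over a finite extension $K/K_0$, with the following properties.
\begin{enumerate}
\item We have $t=(t',t'')$, where $t'$ are coordinates on the deformation space of $X'$, and the Grothendieck--Messing period map embeds $\cD$.
\item The conclusion of Proposition \ref{prop:constant} holds over $\cD$.
\item The monodromy group $G$ of $\cM$ over $\cD$ is open in $Q(\Z_p)$. It equals the decomposition group at each Gauss point of $\cD$ centered at $t=0$.
\item The same holds over $K_1$, with a group $G_1$ open in $(N\rtimes\Sp_{2h})(\Z_p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The isocrystal of $X'(\Lambda)$ has a $\Q_{p^2}$-structure spanned by vectors on which $\varphi^2$ acts by powers of $p$. All sub-isocrystals of its tensor constructions are defined over $\Q_{p^2}$. As $K_0$ has infinite transcendence degree over $\Q_p$, our open set contains a point $x_0$ over some $K$, with regular local-local part, whose Hodge filtration is generic over $\Q_{p^2}$.

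Let $\bH$ be the Tannakian group of the filtered isocrystal of $x_0$. It is defined over $\Q_{p^2}$, and one of its cocharacters splits the filtration. Conjugacy classes of cocharacters are defined over $\overline\Q_p$, hence so is the $\bH$-orbit of the filtration, and this orbit is open. So $\Lie\bH$ contains the whole negative weight space $\Sym^2L^-$, where $L^-$ is the complement to the filtration given by the cocharacter. Note that $L^-$ contains the multiplicative part.

A sub-isocrystal of $D$ of dimension $d$, with $0<d<2h$, meets a generic Lagrangian in dimension $\max(0,d-h)<d/2$. So $D$ has no proper weakly admissible subobject, and the image of $\bH$ in $\GSp(D)$ is reductive. Its Lie algebra then contains the positive weight space as well as the negative one, hence all of $\mathfrak{sp}(D)$. It follows that $\Lie\bH$ contains the whole unipotent radical. The similitude character is nontrivial, so $\dim\bH=\dim Q$. By the theorem of Sen and Serre (\cite[Theorem 2]{Sen}, \cite[Theorem 1]{Serre}), the Galois image $G$ at $x_0$ is open in $Q(\Z_p)$.

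The Galois image $G_1$ over $K_1$ is open in $N\rtimes\Sp_{2h}$. For $h>0$ this holds because the Lie algebra is perfect and $K_1/K$ is solvable. For $h=0$ it follows from Kummer theory, since $\log(1+p)$ and the logarithms of the Serre--Tate parameters are linearly independent over $\Q_p$.

For large $m$, a closed subgroup of $Q(\Z_p)$ with the same image as $G$ modulo $p^m$ equals $G$, and similarly for $G_1$. It remains to take $\cD$ centered at $x_0$, so small that (1) and (2) hold and the cover of level $p^m$ is constant on it.
\end{proof}

\subsection{}\label{sub:vrho} Fix such a $\cD$ and a connected component $\cD_\infty$ of its preimage in $\cM$. Let $\cO$ be the ring of functions on $\cD_\infty$ bounded by $1$. For $\rho\in(0,1)^n$ there is a unique point $\eta_\rho$ of $\cD_\infty$ above the Gauss point $v(t_i)=\rho_i$. Write $E_\rho$ for its residue field and $v_\rho$ for its valuation. For $f\in\cO$, the function $\rho\mapsto v_\rho(f)$ is nonnegative, concave and nondecreasing in each variable. Indeed, at finite level it is proportional to the Gauss valuation of the norm of $f$.

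Call $\rho$ \emph{generic} if $1,\rho_1,\dots,\rho_n$ are linearly independent over $\Q$. In this case the valuation ring of $E_\rho$ has residue field $k$, and each valuation is the value at $\rho$ of a unique affine form with rational coefficients. We identify $v_\rho(f)$ with this form and write $\nabla f\in\Q^n$ for its linear part. For $f\in\cO$ this is the gradient of $v_\rho(f)$.

Fix an open subgroup $J_0\subset\Aut(X')$ which preserves $\cD_\infty$ and fixes the $t_i$ modulo $p^7\cO$. It fixes every $\eta_\rho$.

\begin{lemma}\label{lem:finite}
The lattices $D_T$ on $\cD_\infty$, for $T$ self-dual up to a scalar, are stable under $J_0$. They are finite in number up to scaling.
\end{lemma}
\begin{proof}
They are stable because they are constant on $\cD_\infty$. As $J_0$ spans $\End_{K_0}(D)$, the stable lattices are bounded up to scaling. We may compute the $D_T$ at a deformation of $X'$ defined over a finite extension of $\Q_p$. By \cite[Corollary 2.10]{KLSS}, the groups isogenous to this deformation have finitely many special fibers up to isomorphism. So the $D_T$ lie in finitely many orbits of $\End(X')[1/p]^\times$, and a bounded set meets each orbit in a finite set.
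\end{proof}

\subsection{}\label{sub:translate} A \emph{Hecke translate} is a map $z:\cD_\infty\to\cA_g$ given by an isogeny from the universal abelian scheme which respects polarizations up to a scalar. By Lemma \ref{lem:disc}(2), it lands in the residue disc of a single point $\bar z\in\cA_g(k)$. The $p$-divisible group of $\bar z$ is $X'_T(\Lambda)$, where $X'_T$ is the special fiber of some $\pdiv'_T$.

We make two normalizations which do not affect the valuations of functions of $z$. First, we scale $T$ so that $D_T$ lies in a fixed finite set. Second, we write $T=\bigoplus p^{-w_i}\Z_pe_i$ with $e$ a symplectic basis and $w$ decreasing. Composing $z$ with an element of $G$, we arrange that $e$ lies in a fixed finite set. Let $U\subset\Sp_{2h}$ be the unipotent radical of the stabilizer of $\langle e_1,\dots,e_h\rangle$. Then $U(\Z_p)$ preserves $T$.

Regard $V$ as a space of sections of $\tilde X'$. Consider the finite dimensional $\Q_p$-spaces of sections
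\begin{align*}
\bA_0&=\End(X')\cdot V, & \bA&=\bA_0+\Q_p\,a(\Lambda),\\
\bS_0&=\langle\bA_0,\bA_0\rangle+\Q_p\zeta+\Q_p\varrho, & \bS&=\bS_0+\langle\bA,\bA\rangle+\Q_p\,s(\Lambda,\Lambda),
\end{align*}
where spans are understood and $\varrho$ is omitted when we work over $K$. By the Iwasawa decomposition, the Tate module of $z$ is obtained from a split lattice by an element of $N(\Q_p)$. Multiplying $u(a,s)$ by this element and choosing a basis of the \'etale quotient, we get
\begin{equation}\label{eq:z}
z=[\pdiv'_T,a_z,s_z],\qquad a_z(\Lambda)\subset\bA,\quad s_z(\Lambda,\Lambda)\subset\bS.
\end{equation}

\subsection{}\label{sub:cases} We will use two groups $\Gamma$ of symmetries.

\emph{Case I.} We work over $K$, and $\Gamma=J_0\times(G\cap N)$.

\emph{Case II.} We work over $K_1$, and replace $\cD_\infty$ by a connected component of its base change. The statements of \ref{sub:vrho} about $v_\rho$ still hold, by Lemma \ref{lem:disc}(4). The $u(\alpha,\beta)$, with $\alpha$ valued in $\bA_0$ and $\beta$ in $\bS_0$, form a unipotent $p$-adic Lie group. It acts on $\cM$ over $\cM'$, by left multiplication on $u(a,s)$. Let $\fN$ be a small compact open subgroup of it, and let $J_1$ be a small open subgroup of $J_0\cap\ker c$. We choose them to preserve $\cD_\infty$ and fix the $t_i$ modulo $p^7\cO$, and so that we can form
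\[
\Gamma=\fN\rtimes\bigl(J_1\times(G_1\cap NU)\bigr).
\]

In both cases $\Gamma$ is a compact $p$-adic Lie group fixing every $\eta_\rho$. Let $\gamma_J\in J_0$ be the component of $\gamma\in\Gamma$, acting on $\tilde\mu$ through $c$. The operators $\gamma_J^{-1}\gamma^*$ preserve $\bA$ and $\bS$. Let $\fE\subset\End(\bA\oplus\bS)$ be the $\Z_p$-algebra they generate, which is finite and free over $\Z_p$. Put
\[
\Lambda^+=(\Lambda\otimes\fE)\oplus\Lambda.
\]
The group $\Gamma$ acts on $\Lambda^+$ by left multiplication on $\fE$. We embed $\Lambda$ as a direct summand by $\lambda\mapsto(\lambda\otimes1,\lambda)$.

Let $R\to R^+$ be the resulting map from the deformation ring of $X'_T(\Lambda)$ to that of $X'_T(\Lambda^+)$. Then $\Gamma$ acts on $R^+$ through $\GL(\Lambda^+)\times J_0$. As $z$ varies, there are only finitely many possibilities for $\Gamma$ and its action on $R^+$.

\begin{lemma}\label{lem:enlarge}
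The map $R\to\cO$ given by $z$ extends to a $\Gamma$-equivariant map $R^+\to\cO$. In Case II, $\Lambda^+[1/p]$ has a filtration on whose graded pieces $\Gamma$ acts through algebraic representations of $\ker c\subset J$.
\end{lemma}
\begin{proof}
Using \eqref{eq:z}, define for $\phi,\phi'\in\fE$
\begin{align*}
a^+(\lambda\otimes\phi,\lambda_1)&=\phi\,a_z(\lambda),\\
s^+\bigl((\lambda\otimes\phi,\lambda_1),(\lambda'\otimes\phi',\lambda_1')\bigr)&=\tfrac12\bigl(\phi\,s_z(\lambda,\lambda_1')+\phi's_z(\lambda',\lambda_1)\bigr).
\end{align*}
These restrict to $a_z$ and $s_z$ on $\Lambda$. Applying $\gamma_J^{-1}\gamma^*$ to them is the same as composing them with the action of $\gamma$ on $\Lambda^+$. Also $\gamma^*\pdiv'_T=\gamma_J\pdiv'_T$, since $\Gamma$ preserves $T$. Thus $[\pdiv'_T,a^+,s^+]$ is the required extension.

In Case II, the operators coming from $\fN$ and $G_1\cap NU$ form a normal unipotent subgroup. Those coming from $J_1$ fix $a$, $s$, $\tau$, $\zeta$ and $\varrho$, and act on $\End(X')$ by conjugation. This gives the filtration on $\bA\oplus\bS$, and hence on $\Lambda^+[1/p]$.
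\end{proof}

\section{Valuations of almost invariant functions}\label{sec:gap}

\subsection{}\label{sub:flow} Let a group act continuously by isometries on a valued field. We call $f\neq0$ \emph{$H$-invariant} if $v(\gamma f-f)\geq v(f)+H$ for all $\gamma$. It suffices to check this on topological generators. We use two consequences.

First, in the completion of a Galois extension of a complete $p$-adic field, an element $f$ which is $H$-invariant under the Galois group differs from an element of the base field by a term of valuation at least $v(f)+H-2$. This is the theorem of Ax--Sen--Tate \cite{Ax}.

Second, let $E\{x\}$ be the completion of $E(x_1,\dots,x_m)$, where the $v(x_i)$ are independent modulo $v(E^\times)\otimes\Q$. Its elements are Laurent series $f=\sum c_\alpha x^\alpha$. Suppose $y\in\Z_p$ acts $E$-linearly by
\[
x_i\mapsto x_i\bigl(1+y\psi_i+y^2\psi_i'(y)\bigr),\qquad v(\psi_i),\ v(\psi_i'(y))>0.
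\]
Put $\partial=\sum\psi_ix_i\partial/\partial x_i$. Then $y$ sends $f$ to $f+y\partial f$, up to a term of valuation at least $v(y^2f)$. If $f$ is $H$-invariant, taking $y=p^{\lfloor H/2\rfloor}$ gives $v(\partial f/f)\geq\lfloor H/2\rfloor$. Suppose $f$ is $H$-invariant under several such actions, whose vector fields span the $x_i\partial/\partial x_i$ with bounded denominators. Then
\begin{equation}\label{eq:flow}
v(c_\alpha x^\alpha)\geq v(f)+H/4-O(1)\qquad\text{unless }\alpha\in p^{\lfloor H/4\rfloor}\Z^m.
\end{equation}

From now on we fix a generic $\rho_0\in(0,1)^n$.

\begin{proposition}\label{prop:gap}
There are an open ball $\Delta$ about $\rho_0$ and an integer $d\geq1$ with the following property. Let $\rho\in\Delta$ be generic, and let $f\in E_\rho$ be $H$-invariant under $\Gamma$, with $H\geq d$.
\begin{enumerate}
\item In Case I, the form $d\,v_\rho(f)$ has integer coefficients.
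\item In Case II, $d\,\nabla f\in p^{\lfloor H/d\rfloor}\Z^n$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $E'$ be the residue field at the image of $\eta_\rho$ in $\cM'$, and let $E_1$ be that at its image $\pi(\eta_\rho)$ in $\Fl$. Then $E_\rho$ is the completion of a Galois extension of $E'\{t''\}$, with group $G\cap N$ or $G_1\cap N$. By Ax--Sen--Tate, at the cost of lowering $H$ by $2$, we may assume that $f=\sum c_\alpha t''^\alpha$ lies in $E'\{t''\}$. Let $c_{\alpha_0}t''^{\alpha_0}$ be its leading term.

By \eqref{eq:duality}, there are $\dim\Fl$ rational functions $y_i$ on $\Fl_K$ whose valuations at $\pi(\eta_{\rho_0})$ are independent modulo $\Q$. If $\Delta$ is small, their valuations at $\pi(\eta_\rho)$ are given by the same affine forms, and so remain independent.

(1) An element of $J_0$ multiplies each $t''^\alpha$ by a factor congruent to $1$ modulo $p^6$. So for large $H$ the coefficient $c_{\alpha_0}$ is $3$-invariant under $J_0$. By \eqref{eq:duality} and Ax--Sen--Tate, $v(c_{\alpha_0})$ lies in the value group of $E'^{J_0}$. This field has degree at most $[\Aut(X'):J_0]$ over $E_1$. In turn, the degree of $E_1$ over $K\{y\}$ is at most that of the rational map $y$. Both bounds are independent of $\rho$, so $v_\rho(f)$ has bounded denominators.

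(2) The group $\fN$ acts $E'$-linearly on $E'\{t''\}$. Through the period map, $u(\alpha,\beta)$ acts on the Hodge filtration by the unipotent matrix formed from the images of $\alpha$ and $\beta$ under the quasi-logarithm \cite[\S3.2]{SW13}. The image of $\bA_0$ spans $D\otimes E'$, because $\End(X')$ spans $\End_{K_0}(D)$ and the image of $V$ spans the Hodge filtration. The image of $\varrho$ is $\log(1+p)\neq0$. So the vector fields of $\fN$ span the tangent spaces to the fibers over $\cM'$. By compactness, they do so with denominators bounded independently of $\rho$.

Thus \eqref{eq:flow} applies. Discarding the other terms of $f$, we may assume that all its exponents are divisible by $p^{\lfloor H/4\rfloor}$, and that it is $(H/4-O(1))$-invariant. The remaining monomials are themselves $H/4$-invariant. Hence $c_{\alpha_0}$ is $(H/4-O(1))$-invariant under $J_1$ and under a fixed open subgroup of $U(\Z_p)$. We approximate it by an element of $E'^{J_1}$, as in (1), and take the norm to $E_1$. This gives $f_1\in E_1$ which is $(H/4-O(1))$-invariant under the subgroup of $U(\Z_p)$, and whose valuation is a bounded integer multiple of $v(c_{\alpha_0})$.

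Extend scalars to $\Cp$ and choose a point above $\pi(\eta_{\rho_0})$. By the stability theorem \cite{Kuh}, its residue field is $\Cp\{x\}$, for any rational functions $x_i$ whose valuations form a basis of the value group modulo $\Q$. So $x$ identifies a neighborhood of it with a polyannulus \cite[Theorem 3.4.1]{Ber}. We shrink this until each $y_i$ has the valuation of a fixed monomial on it. For small $\Delta$ it contains a point above $\pi(\eta_\rho)$. The $v(y_i)$ are independent there, hence so are the $v(x_i)$, and the residue field is again $\Cp\{x\}$.

The group $U$ acts transitively on the Lagrangians transverse to $\langle e_1,\dots,e_h\rangle$. So \eqref{eq:flow} applies to $f_1$, uniformly in $\rho$. Its leading exponent is divisible by a power $p^m$ with $m\geq H/16-O(1)$. Together with the divisibility of $\alpha_0$, this proves (2).
\end{proof}

\section{Nowhere density of Hecke orbits}\label{sec:main}

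\subsection{} To treat all Hecke translates at once, we use ultrapowers $\ns X$ along a nonprincipal ultrafilter on $\mathbb N$. An \emph{internal} object is one given by a sequence, and a \emph{standard} object is one given by a constant sequence. The preceding results apply to internal objects term by term. In particular, an internal $\rho$ is generic if almost all its terms are, and $v_\rho(f)$ is then an affine form with coefficients in $\ns\Q$. We now write $x=O(y)$ if $x/y$ is finite, and $x=o(y)$ if $x/y$ is infinitesimal.

Let $\cF$ be the $\Q$-span of the constants in $\ns\Z$ and of the forms $p^{-m}\ell$, where $m\in\ns{\mathbb N}$ and $\ell$ is a standard affine form with rational coefficients.

\begin{lemma}\label{lem:nozero}
A nonzero element of $\cF$ has no zero infinitely close to $\rho_0$.
\end{lemma}
\begin{proof}
If the constant is infinite there is nothing to prove. Otherwise it is standard. Collecting terms, we can then write the element as $\sum_{i=1}^rp^{-m_i}\ell_i$, with $\ell_i\neq0$ and each $m_{i+1}-m_i$ positive and infinite. As $\ell_1(\rho_0)\neq0$, the first term dominates.
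\end{proof}

\begin{theorem}\label{thm:digits}
Let $F$ be a non-zero-divisor on a standard affine open $\Spec B\subset\cA_g$. Let $z$ be an internal Hecke translate with $\bar z\in\Spec B$. If $\rho$ is generic and infinitely close to $\rho_0$, then $v_\rho(F(z))\in\cF$.
\end{theorem}

Note that $F(z)\neq0$, since Hecke correspondences are \'etale in characteristic $0$. The theorem will follow from Propositions \ref{prop:digits} and \ref{prop:slopes}.

\subsection{}\label{sub:ring} We first place $F$ in a Noetherian ring with an action of $\Gamma$, in either of the two cases. By \ref{sub:cases}, $X'_T$, $\Gamma$ and $R^+=W[\![x_1,\dots,x_{n^+}]\!]$ are standard. The point $\bar z$ need not be standard, but it lies on the standard central leaf of $X'_T(\Lambda)$ \cite{Oort}.

Let $Y$ be a nonempty affine open, contained in $\Spec B$, of the smallest standard closed subvariety of this leaf containing $\bar z$. The $p$-divisible group becomes constant on a pro-finite \'etale cover of the perfection of $Y$ \cite[\S4.3]{CS}. Let $\Spec A_0$ be an irreducible component of this cover, and lift $\bar z$ to an internal homomorphism $\ns{A_0}\to\ns k$. This is injective on $A_0$, because $A_0$ is a domain integral over $Y$ and $Y$ is minimal.

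Consider the subrings $A\subset\ns k$ which are perfections of finitely presented $A_0$-algebras. By generic finite presentation, they form a directed system with union $\ns k$. For each of them our internal homomorphism extends to $\ns A$. Put
\[
\cR=\varinjlim_A\,W(A)[\![x_1,\dots,x_{n^+}]\!].
\]
This is a local ring with residue field $\ns k$. Weierstrass division holds in $\cR$, since each division requires inverting only one element of $A$. The usual induction on $n^+$ then shows that $\cR$ is Noetherian and regular. The $x_i$ form a $p$-basis of $\cR/p$.

The group $\Gamma$ acts on $\cR$, and Lemma \ref{lem:enlarge} gives an equivariant homomorphism $\cR\to\ns\cO$. We apply $v_\rho$ to elements of $\cR$ through this map. The Serre--Tate theorem gives a homomorphism $B\to W(A_0)\widehat\otimes R\to\cR$.

The trivialization at $\bar z$ given by $A_0$ differs from the one in \eqref{eq:z} by an internal element of $\GL(\Lambda)\times\Aut(X'_T)$. We absorb its first component into the basis chosen in \eqref{eq:z}. The second is a standard element times an element of $\ns{J_0}$. We absorb the former into the map $B\to\cR$, and the latter does not change any $v_\rho$. So the image of $F$ in $\cR$ has valuation $v_\rho(F(z))$ for all $\rho$.

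\begin{lemma}\label{lem:trivial}
Let $\fp\subset\cR$ be a $\Gamma$-stable prime containing $p$, and let $\bar\kappa$ be an algebraic closure of its residue field. Let $\tilde\Gamma$ be a group mapping to $\Gamma$ and acting compatibly on $\bar\kappa$. If $I\subset\cR$ is a $\Gamma$-stable ideal, then $I\otimes_\cR\bar\kappa$ is spanned by the invariants of a subgroup of finite index in $\tilde\Gamma$.
\end{lemma}
\begin{proof}
Let $\pdiv$ be the universal $p$-divisible group over $R^+$, and let $(S,\fm)$ be the polarized deformation ring of $\pdiv_{\bar\kappa}$. We may regard $R^+$ as a completed local ring of a Siegel moduli scheme, with the $x_i$ as \'etale coordinates. By Serre--Tate, $S$ is the completed local ring of this scheme over $W(\bar\kappa)$ at the given $\bar\kappa$-point.

Since the $x_i$ form a $p$-basis, there is a unique lift $\iota:\cR_\fp\to S$ of $\cR_\fp\to\bar\kappa$ with $\iota(x_i)=x_i$. The group $\iota^*\pdiv$ is the universal deformation. In characteristic $p$, the conormal space at $\fp$ injects into the fiber of the absolute differentials, which have the basis $dx_i$. So $\iota$ takes a regular system of parameters to part of one, and is flat.

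Each $\gamma\in\tilde\Gamma$ gives a semilinear automorphism of $\pdiv_{\bar\kappa}$, and hence an automorphism of $S$. The maps $\gamma\iota$ and $\iota\gamma$ pull $\pdiv$ back to the same deformation. They therefore agree on the $x_i$, and so are equal.

Write the Dieudonn\'e module of $\pdiv_{\bar\kappa}$ as a lattice $M$ in $D_0\otimes_WW(\bar\kappa)$, with $D_0$ an isocrystal over $k$. Then $\gamma$ acts as $j_\gamma\otimes\gamma$, where $\gamma\mapsto j_\gamma$ is a homomorphism to the $p$-adic group of automorphisms of $D_0$. It has bounded image, since the action preserves $M$. After passing to a subgroup of finite index, we may thus assume that $j_\gamma$ preserves $M$ and is congruent to $1$ modulo a high power of $p$.

Let $\kappa_0\subset\bar\kappa$ be the fixed field of this subgroup. Any lattice over $W(\bar\kappa)$ stable under the $1\otimes\gamma$ descends to $W(\kappa_0)$, by uniqueness of the Hermite normal form. So $\pdiv_{\bar\kappa}$ and $S$ descend. Given $r$, we may assume that the $j_\gamma$ act trivially on $S/\fm^r$, by Drinfeld's rigidity lemma \cite[Lemma 1.1.3]{Katz}. Our subgroup then acts on $S/\fm^r$ only through the coefficients $W(\bar\kappa)$. By the same descent, the image of $IS$ in $S/\fm^r$ is generated by invariants.

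For large $r$ this image surjects onto $IS/\fm IS$, by Artin--Rees. By flatness, $IS/\fm IS=I\otimes_\cR\bar\kappa$.
\end{proof}

\begin{proposition}\label{prop:digits}
Suppose we are in Case I. Let $\rho$ be generic and infinitely close to $\rho_0$, and let $F\in\cR$ have $v_\rho(F)\neq\infty$. Suppose that $v_{\rho'}(F)\geq v_\rho(F)-O(1)$ for all $\rho'$ in a standard ball about $\rho_0$. Then $v_\rho(F)\in\cF$.
\end{proposition}
\begin{proof}
Write $v=v_\rho$. The inequality is automatic when $v(F)=O(1)$. We may assume that $\varepsilon=\min(v(F),1)$ is positive. On the standard ball we then have
\begin{equation}\label{eq:lower}
v_{\rho'}(F)\geq v(F)-O(\varepsilon).
\end{equation}
Let $\fp$ be the set of elements of $\cR$ whose valuation is not $o(\varepsilon)$. This is a $\Gamma$-stable prime containing $p$ and $F$. An element outside $\fp$ either has valuation $0$ or gives a strictly larger prime by the same construction. By Noetherian induction, we may assume that all elements outside $\fp$ have valuation in $\cF$.

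Let $\bar E$ be the internal algebraic closure of $E_\rho$. Let $\cV\subset\bar E$ be the ring of elements whose valuation is nonnegative or $o(\varepsilon)$. It is a valuation ring, with maximal ideal $\fn$, and $\cV/\fn$ contains $\cR/\fp$. Let $\bar\kappa$ be the algebraic closure of the fraction field of $\cR/\fp$ in $\cV/\fn$. Then $v$ induces a valuation on $\bar\kappa$, with values in $\cF$.

Let $\tilde\Gamma$ be the group of internal automorphisms of $\bar E$ lying over standard elements of $\Gamma$. Let $I\subset\cR$ be generated by the $\Gamma$-orbit of $F$. There is an equivariant $\bar\kappa$-linear map
\[
I\otimes_\cR\bar\kappa\longrightarrow F\cV/F\fn .
\]
By Lemma \ref{lem:trivial}, its source is spanned by the invariants of a subgroup $\tilde\Gamma_1$ of finite index. Let $f\in\bar E$ represent a nonzero image of such an invariant. We claim that $v(f)$ lies in $\cF$ and does not depend on $f$.

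We may take $f$ to be a combination of elements of $I$ with coefficients integral over $\cR_\fp$. It then satisfies an equation of standard degree
\[
\Phi_0f^r+\Phi_1f^{r-1}+\dots+\Phi_r=0,\qquad\Phi_i\in I^i,\quad\Phi_0\notin\fp.
\]
At least two terms, with indices $i\neq j$, have minimal valuation. As $v(f)=v(F)+o(\varepsilon)$, we have $v(\Phi_i)=i\,v(F)+o(\varepsilon)$, and likewise for $j$. On the other hand $v_{\rho'}(\Phi_i)\geq i\,v_{\rho'}(F)$ for all $\rho'$, since $\Gamma$ fixes each $\eta_{\rho'}$. By \eqref{eq:lower} and concavity, $\nabla\Phi_i$ and $\nabla\Phi_j$ are $O(\varepsilon)$. Since $(i-j)v(f)=v(\Phi_i)-v(\Phi_j)$, we obtain $\nabla f=O(\varepsilon)$.

The image of $\tilde\Gamma_1$ in $\Gamma$ has finite index. It is therefore open, and has finitely many topological generators. Their lifts to $\tilde\Gamma_1$ multiply $f$ by elements of $1+\fn$. So a standard power of the norm of $f$ to $E_\rho$ is $c\varepsilon$-invariant under this open subgroup, for some standard $c>0$. Taking a product over cosets gives $f_1\in E_\rho$ which is $c\varepsilon$-invariant under $\Gamma$, and whose valuation is a standard multiple of $v(f)$.

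Choose $m\in\ns{\mathbb N}$ with $p^m\varepsilon$ finite and not infinitesimal. After increasing $m$ by a standard amount, Proposition \ref{prop:gap}(1) applies to $f_1^{p^m}$. So the form $p^mv(f)$ has coefficients in $\Q\cdot\ns\Z$. Its linear part is finite, hence standard. If $\varepsilon$ is infinitesimal, its constant term is also finite, hence standard. Otherwise $m$ is standard. In either case $v(f)\in\cF$.

If $f'$ is another such element, then $p^m(v(f)-v(f'))$ has standard linear part and infinitesimal value at $\rho$. It is thus a standard form vanishing at $\rho_0$, and so is zero. This proves the claim.

The valuation $v$ on $\bar E$ has residue field $\ns k$. So $v(f'-[b]f)>v(f)$ for some $b\in\ns k$. But $f'-[b]f$ also represents the image of an invariant, and by the claim this image is zero. Hence the image of $I\otimes\bar\kappa$ is the line $\bar\kappa f$. It contains $F$, so $v(F)\in v(\bar\kappa^\times)+v(f)\subset\cF$.
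\end{proof}

\subsection{} It remains to check the hypothesis of Proposition \ref{prop:digits} when $v_\rho(F)$ is infinitely large. This can happen in positive $p$-rank, where a Hecke translate can make an extension arbitrarily close to split. Here we use the larger group of symmetries.

\begin{lemma}\label{lem:unipotent}
Suppose we are in Case II. Let $H$ be positive and infinite, and let $\fq\subset\ns\cO$ be the prime of elements $\Phi$ for which $v_\rho(\Phi)$ is not $o(H)$. Let $\mathbb K$ be its residue field. If $I\subset\cR$ is a $\Gamma$-stable ideal, then the semilinear representation $I\otimes_\cR\mathbb K$ of $\Gamma$ is a successive extension of trivial ones.
\end{lemma}
\begin{proof}
Call such a representation unipotent. This property passes to subquotients, extensions, duals and tensor products. Let $\fp\subset\cR$ be the preimage of $\fq$, with residue field $\kappa$. Note that $p\notin\fp$.

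By Artin--Rees, $I\otimes\kappa$ has a finite stable filtration whose graded pieces are subquotients of symmetric powers of $\fp\otimes\kappa$. By Weierstrass division, $\cR/\fp$ is finite over a ring of the same kind as $\cR$ in a subset of suitable coordinates. This extension is generically separable, so $\fp\otimes\kappa$ injects into $\widehat\Omega^1_{R^+/W}\otimes\kappa$. By the Kodaira--Spencer isomorphism the latter is $\Sym^2\omega\otimes\kappa$, where $\omega$ is the Hodge bundle. These maps are equivariant, as $\Gamma$ preserves the polarization.

The bundle $\omega$ is an extension of $\Lambda^+\otimes R^+$ by $\omega_{\pdiv'_T}$. The Hodge--Tate map $T\otimes\mathbb K\to\omega_{\pdiv'_T}\otimes\mathbb K$ is surjective, because at $\eta_\rho$ its integral cokernel is killed by a fixed power of $p$ \cite[Th\'eor\`eme II.1.1]{Far}. As $\Gamma$ acts on $T$ through $U$, the representation $\omega_{\pdiv'_T}\otimes\mathbb K$ is unipotent.

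The same applies to $\omega_{\pdiv'}$, and hence, by the Hodge filtration, to $D\otimes\mathbb K$. Over $K_0$, every algebraic representation of $\ker c$ is a summand of a sum of tensor powers of $D$. So $\Lambda^+\otimes\mathbb K$ is unipotent, by Lemma \ref{lem:enlarge}.
\end{proof}

\begin{proposition}\label{prop:slopes}
Suppose we are in Case II. Let $\rho$ be generic and infinitely close to a standard point of $\Delta$, and let $F\in\cR$ have $v_\rho(F)\neq\infty$. Then $\nabla F$ is finite at $\rho$.
\end{proposition}
\begin{proof}
Suppose not. We move along the line $\rho+y(1,\dots,1)$, and call the derivative in $y$ the slope. The coordinates of $\nabla F$ are nonnegative, so the concave function $v(F)$ has infinite slope at $y=0$.

We first find an interval on which the slope varies little, as in Borel's growth lemma. Let $\nu$ be the left slope at $y$. If the slope exceeds $2\nu$ somewhere in $[y-3\nu^{-1/2},y]$, replace $y$ by the left endpoint and repeat. Each step at least doubles $\nu$, so the total displacement is infinitesimal and this internal process stops. Moving $\rho$ to a generic point in the middle third of the last interval, we may assume that the slope lies in $[\nu,2\nu]$ for $|y|\leq\nu^{-1/2}$, with $\nu$ infinite.

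Put $H=\nu^{1/2}$ and $v=v_\rho$. Let $\cV\subset E_\rho$ be the ring of elements whose valuation is nonnegative or $o(H)$, with maximal ideal $\fn$. Let $I$ be generated by the $\Gamma$-orbit of $F$. By Lemma \ref{lem:unipotent}, the nonzero image of
\[
I\otimes_\cR\mathbb K\longrightarrow F\cV/F\fn
\]
contains a nonzero invariant. Represent it by $f=\Phi/\Psi$, with $\Phi\in I\cdot\ns\cO$ and $\Psi\in\ns\cO$, where $v(\Psi)=o(H)$ and $v(\Phi)=v(F)+o(H)$.

We have $v_{\rho'}(\Phi)\geq v_{\rho'}(F)$ for all $\rho'$. Applying this at $y=\pm\nu^{-1/2}$ and using concavity, we find that the slope of $v(\Phi)$ at $\rho$ lies between $\nu-o(\nu)$ and $2\nu+o(\nu)$. Since $v(\Psi)$ is concave and nonnegative, its slope is $o(H)$. So the slope of $v(f)$ lies between $\nu/2$ and $3\nu$.

On the other hand, $\Gamma$ is topologically finitely generated, so $f$ is $cH$-invariant for some standard $c>0$. By Proposition \ref{prop:gap}(2), $d$ times the slope of $v(f)$ is an integer divisible by $p^{\lfloor cH/d\rfloor}$. This power of $p$ is larger than $3d\nu=3dH^2$, a contradiction.
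\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:digits}]
The function $\rho\mapsto v_\rho(F(z))$ is the same over $K$ and over $K_1$. By Proposition \ref{prop:slopes}, its gradients at the generic points of a smaller standard ball about $\rho_0$ are finite. They form an internal set, so they have a standard bound. Hence Proposition \ref{prop:digits} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replacing $Z$ by the union of its conjugates, we may assume it is defined over $K_0$. Cover $\cA_g$ by finitely many affine opens, and on each choose a non-zero-divisor vanishing on $Z$.

Suppose the Hecke orbit is dense in a nonempty open subset of one of our residue discs, and choose $\cD$ inside it as in Lemma \ref{lem:disc}. Prescribing rational values for the $v(t_j)$ is an open condition. So there are points $x_i\in\cD_\infty(\Cp)$ and Hecke translates $z_i$ such that $z_i(x_i)\in Z$ and $\rho^{(i)}=v(t(x_i))$ tends to $\rho_0$. We may assume that all the $\bar z_i$ lie in one of our affine opens, with function $F$.

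The function $F(z_i)$ is defined at finite level. Its norm to $\cD$ is a nonzero power series vanishing at $x_i$, so its Gauss valuation is not affine near $\rho^{(i)}$. Thus there are two distinct affine forms which agree at $\rho^{(i)}$, each of which equals $v_\rho(F(z_i))$ at some generic $\rho$ within $1/i$ of $\rho^{(i)}$.

In the ultrapower, both forms lie in $\cF$ by Theorem \ref{thm:digits}. Their difference is nonzero and vanishes at a point infinitely close to $\rho_0$. This contradicts Lemma \ref{lem:nozero}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jac}]
For $g\geq4$ the closure of the Torelli locus is a proper subvariety, so its Hecke orbit is nowhere dense among the lifts of $\bar A$. The lifts with endomorphism ring larger than $\Z$ are also nowhere dense \cite[Proposition 1.13]{MP}. For any other lift, every isogeny to a Jacobian respects polarizations up to a scalar.
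\end{proof}

\end{document}
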